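\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[boxruled,linesnumbered,lined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}{Remark}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Ball}{\mathrm{Ball}}
\newcommand{\Fwd}{\mathrm{Fwd}}
\newcommand{\Bwd}{\mathrm{Bwd}}
\newcommand{\Comp}{\mathrm{Comp}}
\newcommand{\Done}{\mathit{Done}}
\newcommand{\Hop}{\textnormal{\textsc{Hop}}}
\newcommand{\Look}{\textnormal{\textsc{Look}}}
\newcommand{\Search}{\textnormal{\textsc{Search}}}

\title{Graph Search in Almost Linear Time and Sublinear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

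\begin{abstract}
We show that a directed graph in read-only memory can be searched in almost linear time with far less than one bit of working space per vertex. For $2\le k\le n/\log^2 n$, we give a deterministic algorithm that performs breadth-first search, and hence decides $s$--$t$ reachability, in $(n+m)\,2^{O(\log^2k)}\log^{O(1)}n$ time using $O(n/k)$ bits. Thus $o(n)$ bits suffice for near-linear time, and $n/2^{\Omega(\sqrt{\log n})}$ bits suffice for time $O((n+m)n^\delta)$, for every fixed $\delta>0$. A Las Vegas algorithm with the same bounds outputs the strongly connected components in topological order.

The earlier near-linear-time algorithms for these problems use $\Omega(n)$ bits. The sublinear-space algorithm of Barnes, Buss, Ruzzo and Schieber (1992) reaches $n/2^{\Theta(\sqrt{\log n})}$ bits, which is still the best bound for polynomial time, but it takes at least $(n+m)n^{1-o(1)}$ time in the worst case. We obtain a space bound of the same form in nearly the time of an unrestricted search.
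\end{abstract}

\section{Introduction}

A graph search must avoid exploring the same vertex again and again. The usual remedy is to keep a visited mark for every vertex. Work on space-efficient graph algorithms has shown that the rest of the search, such as the stack or the queue, can be squeezed into about as much space as these marks at almost no cost in time. The marks themselves have remained. In this paper we remove them for breadth-first search (BFS) and for the standard directed applications of depth-first search (DFS): reachability, topological sorting and strongly connected components.

\subsection{Model of Computation}

We use the register input model \cite{Fre87}. The input is read-only, the output is write-only, and we count the bits of a separate random-access working memory. Operations on words of $\Theta(\log n)$ bits take constant time.

The input $G=(V,E)$ is a directed graph on $V=\{1,\dots,n\}$ with $m$ edges and no loops or parallel edges. An undirected edge is treated as two opposite edges. We use the representation of Hagerup \cite{HagDFS}. Every vertex has an \emph{out-array} and an \emph{in-array} listing its out-neighbors and in-neighbors. \emph{Cross links} lead from each of the two entries of an edge to the other. Cross links are needed only for determinism: if the arrays are sorted, binary search replaces them, and otherwise random bits do (Section~\ref{sec:nolinks}).

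Logarithms are binary. The notation $\Ot(\cdot)$ hides a factor $\log^c n$, where $c$ is an absolute constant.

\subsection{The Graph Search Problem}

Asano et al.\ \cite{Asa14} and Elmasry, Hagerup and Kammer \cite{EHK15} showed that DFS can be performed in near-linear time with $O(n)$ bits. The time was lowered to $O(n+m\log^*n)$ by Hagerup \cite{HagDFS} and to $O(m+n\log^*n)$, with randomization, by Choudhari, Gupta and Sharma \cite{CGS18}. BFS can be performed in linear time with $O(n)$ bits \cite{EHK15}, and even with $n\log 3+O(\log^2n)$ bits \cite{HagBFS}. Strongly connected components and topological orders can be found in linear time with $O(n\log\log n)$ bits \cite{EHK15}. Hagerup \cite{HagBFS} points out that every reasonably fast BFS algorithm known to him maintains a color for each vertex.

Below $n$ bits the known algorithms are much slower. Savitch's algorithm \cite{Sav70} uses $O(\log^2n)$ bits and $n^{O(\log n)}$ time. Barnes, Buss, Ruzzo and Schieber \cite{BBRS98} decide directed reachability with $O(n/k)$ bits in $2^{O(\log^2k)}n^{O(1)}$ time. This gives $n/2^{\Theta(\sqrt{\log n})}$ bits in polynomial time, which remains the best bound; see \cite{CDKMR26} for a recent account and a catalytic version. However, their algorithm reads the whole graph again after every few layers of the search. Fast algorithms with sublinear space are known for undirected connectivity \cite{Kos13}, but they handle neither distances nor directions. For separable graphs, DFS and BFS can be run with $o(n)$ bits on top of a writable $\Theta(n)$-bit encoding of the graph \cite{EKM25,Mei26}. This leaves the following question.

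\begin{center}
\emph{Can an arbitrary graph be searched in near-linear time using $o(n)$ bits?}
\end{center}

We show that it can.

\begin{theorem}\label{thm:main}
Let $2\le k\le n/\log^2n$. There is a deterministic algorithm that performs a BFS of $G$ from a given vertex $s$ in
\[
\Ot\bigl((n+m)\,2^{O(\log^2k)}\bigr)
\]
time using $O(n/k)$ bits. It outputs the vertices reachable from $s$ in order of distance, each with its distance and its parent in a BFS tree.
\end{theorem}

\begin{theorem}\label{thm:scc}
A Las Vegas algorithm outputs the strongly connected components of $G$ in topological order, within the space bound of Theorem~\ref{thm:main} and, in expectation, within its time bound. In particular, it topologically sorts an acyclic graph.
\end{theorem}

Three choices of $k$ give the following.

\begin{corollary}
The problems in Theorems~\ref{thm:main} and~\ref{thm:scc} can be solved
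\begin{enumerate}
\item in $\Ot(n+m)$ time with $n/2^{\Omega(\sqrt{\log\log n})}$ bits;
\item in $(n+m)n^{o(1)}$ time with $O(n/2^{(\log n)^c})$ bits, for every fixed $c<1/2$;
\item in $O((n+m)n^\delta)$ time with $n/2^{\Omega(\sqrt{\log n})}$ bits, for every fixed $\delta>0$.
\end{enumerate}
\end{corollary}

A time bound polynomial in $k$ as well as in $n$ would put directed reachability in polynomial time and $n^{1-\Omega(1)}$ space, which is a long-standing open problem. The lower bound of Edmonds, Poon and Achlioptas \cite{EPA99} for the restricted NNJAG model has a quasi-polynomial factor like ours, up to a factor $\log\log n$ in the exponent. That model does not allow edges to be followed backwards, so the lower bound does not apply to our algorithm.

We do not compute a DFS tree. Whether this can be done within our bounds remains open. We also make no attempt to optimize the hidden constants and logarithmic factors, which are large.

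\section{Overview}

\subsection{Previous Approach (Barnes et al.\ \cite{BBRS98})}

Fix a spacing $L$. For some residue $\rho$, the BFS layers with index congruent to $\rho$ modulo $L$ contain at most $n/L$ vertices in total. Barnes et al.\ store only these layers, which we call \emph{landmarks}. The visited set is then a ball of radius $O(L)$ around the landmarks. A Savitch-like recursion on blocks of vertices lists such a ball in little space.

This recursion always works on the whole graph. It is efficient when it reveals a large layer, but a graph may have $\Theta(n)$ small layers. A search through small layers must repeatedly ask whether one particular vertex has been visited, and each answer determines the next question. So these questions cannot be answered in a batch.

\subsection{Our Approach}

We keep the landmarks and the recursion, and add an \emph{oracle} of $O(n/k)$ bits that answers such questions one at a time. The oracle is rebuilt only $O(k\log n)$ times. Vertices found since the last rebuild are stored explicitly.

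Let $R$ be the set that the oracle must recognize. By passing to a layered graph, we may assume that no edge leaves $R$. We could test whether $x\in R$ by searching backwards from $x$ for a landmark. But this search also enters vertices outside $R$, and even with bounded degrees its cost is exponential in $L$.

Instead we square the graph $O(\log L)$ times and reduce the degrees after each squaring. While building the oracle we can list $R$, so we can store a small set $Z\subseteq R$ of our choice. Every out-neighbor of $Z$ is then known to be in $R$, and its incoming edges can be deleted. We choose $Z$ greedily, so that every vertex of $R$ is left with few outgoing edges. Now a vertex that still has many outgoing edges is known to be \emph{outside} $R$, and these edges can be deleted as well. The remaining graph is sparse, so it has few vertices of large in-degree, and for those we store the answer. Each round multiplies the cost of a query by $k^{O(1)}$.

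The input graph needs separate treatment, since its degrees are unbounded. A vertex of degree $d$ may be tested by each of its $d$ neighbors, and we cannot read its whole array every time. We arrange that a vertex which is tested often has many stored witnesses, spread throughout its array. Then each test stops early.

\begin{remark}
Alternating squaring with degree reduction is the pattern of Reingold \cite{Rei08} and of Rozenman and Vadhan \cite{RV05}. They reduce degrees with expanders, in undirected and regular directed graphs. Here a small amount of stored information about $R$ takes the place of the expander. Covering high-degree vertices by a small dominating set is familiar from Aingworth et al.\ \cite{ACIM99}. Our implicit graphs are evaluated in the manner of local computation algorithms \cite{RTVX11}.
\end{remark}

\section{Preliminaries}

We take $k$ to be an integer and assume $k\le n^\gamma$ for a small absolute constant $\gamma>0$. Then every term $(k\log n)^{O(1)}$ in our space bounds is $O(n/k)$. For larger $k$ our time bound is $n^{O(\log n)}$, and both theorems follow from Savitch's algorithm, which computes any distance in $O(\log^2n)$ bits. (For Theorem~\ref{thm:scc}, order the components by the number of vertices they reach.)

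We use the following notation.
\begin{itemize}
\item $L=k^2$, $\tau=k^5$ and $b=\lceil n/(k\log n)\rceil$.
\item A running time is \emph{cheap} if it is $\Ot((n+m)2^{O(\log^2k)})$. A cheap computation may be repeated $(k\log n)^{O(1)}$ times and remains cheap.
\item $\Ball(\Lambda,r)$ is the set of vertices of $G$ at distance at most $r$ from the set $\Lambda$.
\item To \emph{list} a set is to produce its elements in increasing order, one at a time and on demand.
\item A set is \emph{testable} if membership in it can be decided in $\Ot(1)$ time.
\item A \emph{$U$-entry} of an adjacency array is an entry that belongs to the set $U$. \emph{Consecutive} $U$-entries are consecutive once all other entries are ignored.
\end{itemize}

\begin{lemma}[Packed sets]\label{lem:packed}
Let $N=n^{O(1)}$ and $\sigma\ge2$. A set of at most $N/\sigma$ elements of $\{1,\dots,N\}$, inserted in increasing order, can be kept in $O((N/\sigma)\log\sigma+\log N)$ bits. Insertions and membership tests take $\Ot(1)$ time.
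\end{lemma}

\begin{proof}
Write each gap $g$ between successive elements in a prefix-free code of $O(\log 2g)$ bits. By concavity, $z$ elements take $O(z\log(4N/z))$ bits. For every $\lceil\log N\rceil$-th element, also record its value and its position in the code. This takes $O(z+\log N)$ bits. A membership test performs a binary search on these records and then decodes $O(\log N)$ gaps.
\end{proof}

The next lemma is the short-path recursion of \cite{BBRS98}. We include the proof to show its dependence on $m$.

\begin{lemma}\label{lem:ball}
If $\Lambda$ is testable and $r\le2L$, then $\Ball(\Lambda,r)$ can be listed in cheap time using $O(n/k)$ bits.
\end{lemma}

\begin{proof}
Cut $V$ into $\tau$ intervals of at most $\lceil n/\tau\rceil$ vertices. Let $J$ be an interval, and let $Y$ be a subset of an interval, given as a bit vector. We compute the bit vector $\Hop(Y,J,r)=J\cap\Ball(Y,r)$. For $r\le1$, one pass over the graph suffices. For $r\ge2$,
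\[
\Hop(Y,J,r)=\bigcup_{K}\Hop\bigl(\Hop(Y,K,\lfloor r/2\rfloor),J,\lceil r/2\rceil\bigr),
\]
where $K$ ranges over the intervals. The recursion has depth $O(\log k)$. Each call makes $2\tau$ recursive calls and holds $O(1)$ vectors. For each $J$ in turn, we list the union of $\Hop(\Lambda\cap I,J,r)$ over all intervals $I$. The time is $\Ot(\tau^2(2\tau)^{O(\log k)}(n+m))$ and the space is $O((n/\tau+\log n)\log k)$ bits.
\end{proof}

The procedure $\Search(a,p,W)$ decides whether the adjacency array $a$ has a $W$-entry. It inspects the entries in order of increasing distance from position $p$ and stops at the first $W$-entry.

\begin{lemma}\label{lem:search}
Let $a$ be an array with $d\ge1$ entries.
\begin{enumerate}
\item[(a)] Suppose that every $t$ consecutive $U$-entries of $a$ include a $W$-entry. If one search starts at each $U$-entry, then $O(td)$ entries are inspected in total.
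\item[(b)] Suppose that $W$ grows with time. Suppose also that each search starts at an entry outside $W$, which joins $W$ before the next search in $a$. Then $O(d\log 2d)$ entries are inspected in total.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A search that starts at a $W$-entry stops at once. Consider a maximal interval of $a$ without $W$-entries, and let $g$ be its length. It contains fewer than $t$ starting positions. It is either the whole array or adjacent to a $W$-entry, so each search that starts in it inspects $O(g)$ entries. The lengths $g$ sum to at most $d$.

(b) Let $1\le g\le d$. If a search inspects an entry at distance $g$, then no earlier search started at distance less than $g$ from it. Hence at most $\lceil d/g\rceil\le2d/g$ searches do so, and each inspects at most two entries at that distance. Now sum over $g$.
\end{proof}

\section{Our Algorithm}\label{sec:algo}

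We describe a BFS from an arbitrary testable set $F$ of sources. Theorem~\ref{thm:main} is the case $F=\{s\}$. Let $V_j$ be the set of vertices at distance $j$ from $F$, and let $V_{\le j}=\Ball(F,j)$.

A \emph{run} of the algorithm has a parameter $\rho\in\{1,\dots,L\}$. The layers $V_\rho,V_{\rho+L},V_{\rho+2L},\dots$ are called \emph{kept}. The run is in \emph{state $d$} if it has output $V_0,\dots,V_d$ and holds two sets:
\begin{itemize}
\item $\Lambda$, the union of $F$ and the kept layers with index at most $d-L$;
\item $Q$, the kept layer with index in $(d-L,d]$, if there is one.
\end{itemize}
The sets $\Lambda\setminus F$ and $Q$ are packed. Let $e$ be the largest index of a kept layer included in $\Lambda$, or $0$ if there is none, and put $r=d-e$.

\begin{observation}\label{obs:state}
In state $d$ we have $r<2L$ and $V_{\le d}=\Ball(\Lambda,r)$.
\end{observation}

\begin{proof}
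If $e=0$, then $\Lambda=F$ and $r=d<\rho+L\le2L$. Otherwise $L\le r<2L$. Since $\Lambda\subseteq V_{\le e}$, the ball is contained in $V_{\le d}$. Conversely, consider a shortest path from $F$ to a vertex of $V_j$ with $j\le d$. If $j\ge e$, the path meets $V_e$ at most $r$ steps before its end. If $j<e$, it meets $\Lambda$ fewer than $L$ steps before its end.
\end{proof}

\begin{lemma}\label{lem:layer}
In state $d$, the layer $V_{d+1}$ can be listed, with a parent for each vertex, in cheap time using $O(n/k)$ bits.
\end{lemma}

\begin{proof}
Cut $V$ into $\lceil n/b\rceil$ intervals of at most $b$ vertices. For each interval $I$, list $V_{\le d}$ by Lemma~\ref{lem:ball}. Mark each listed vertex $u$ if it lies in $I$, and record $u$ as the parent of all its out-neighbors in $I$. The unmarked vertices that received a parent form $V_{d+1}\cap I$, and their parents lie in $V_d$.
\end{proof}

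A run outputs $V_0=F$, enters state $0$, and then repeats Algorithm~\ref{alg:phase}. The algorithm uses an oracle for membership in $V_{\le d}=\Ball(\Lambda,r)$, which we construct in Sections~\ref{sec:info} and~\ref{sec:build}. The set $T$ holds the vertices found in the current phase, with their layers and parents. The set $\Done\subseteq T$ holds those whose out-arrays have been scanned. Both are balanced search trees, and $T$ is also linked in order of insertion.

\begin{algorithm}[ht]
\caption{One phase, starting in state $d$}\label{alg:phase}
output $V_{d+1}$ using Lemma~\ref{lem:layer}, and set $d'\leftarrow d+1$\;
\If{$0<|V_{d+1}|\le b$}{
  build an oracle for $V_{\le d}$, and set $T\leftarrow V_{d+1}$ and $\Done\leftarrow\emptyset$\;
  \While{$V_{d'}\ne\emptyset$}{
    \ForEach{$u\in V_{d'}$}{
      \ForEach{out-neighbor $v$ of $u$ with $v\notin T$}{
        \If{$\Search(\text{in-array of }v,\ \text{position of }u,\ \Done)$ finds nothing}{
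          \If{the oracle says that $v\notin V_{\le d}$}{
            add $v$ to $T$, in layer $d'+1$ and with parent $u$\;
            \lIf{$|T|>b$}{discard layer $d'+1$ and leave the while loop}
          }
        }
      }
      add $u$ to $\Done$\;
    }
    set $d'\leftarrow d'+1$ and output $V_{d'}$\;
  }
}
end the run if $V_{d'}=\emptyset$, and otherwise move to state $d'$\;
\end{algorithm}

To move to state $d'$, we merge the old packed sets with the newly found kept layers. These layers can be listed from $T$, or by applying Lemma~\ref{lem:layer} again. Before merging we count their vertices. If the kept layers found so far have more than $n/L$ vertices in total, the run is \emph{abandoned}.

The full algorithm tries $\rho=1,\dots,L$ with the output suppressed. It then repeats, with output, a run that was not abandoned.

\begin{lemma}\label{lem:phase}
Given a correct oracle, a phase outputs the correct layers and queries each vertex at most once. Apart from building and querying the oracle, it takes cheap time.
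\end{lemma}

\begin{proof}
Consider a vertex $v\notin V_{d+1}$, and the first time in the phase that an edge into $v$ is scanned. No in-neighbor of $v$ is in $\Done$ yet, so the oracle is queried. Thus $v$ enters $T$ exactly if $v\notin V_{\le d}$. When a later edge into $v$ is scanned, the tail of the first edge is in $\Done$. So either $v\in T$ or the search succeeds, and $v$ is skipped without a query. The while loop is therefore an ordinary BFS, continued from $V_{d+1}$.

The searches in each in-array satisfy Lemma~\ref{lem:search}(b), so the loop takes $\Ot(n+m)$ time apart from the queries. The remaining steps are cheap by Lemmas~\ref{lem:packed} and~\ref{lem:layer}.
\end{proof}

\section{Information in the Oracle}\label{sec:info}

Fix a testable set $\Lambda$ and a radius $r\le2L$. Define a layered graph $\Gamma$ with vertices $(v,i)$ for $v\in V$ and $0\le i\le r$. It has an edge from $(u,i)$ to $(v,i+1)$ whenever $uv\in E$ or $u=v$. It has $N=(r+1)n\le3k^2n$ vertices and $M=r(n+m)$ edges, and we number the vertices layer by layer. We do not store $\Gamma$. Its arrays and cross links are computed from those of $G$ in constant time per access, with the edge for $u=v$ placed last in each array.

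Let $S_0=\Lambda\times\{0\}$, and let $R$ be the set of vertices reachable from $S_0$ in $\Gamma$. Then $(v,i)\in R$ if and only if $v\in\Ball(\Lambda,i)$. So $R$ can be listed in cheap time by Lemma~\ref{lem:ball}, and it suffices to build an oracle for $R$. Call a set of vertices of $\Gamma$ \emph{small} if it has at most $N/\tau$ elements. Small sets are stored in packed form.

\begin{definition}
A \emph{skeleton of depth $h$} is a pair $(H,S)$, where $H$ is a directed graph on the vertices of $\Gamma$ and $S\subseteq R$, such that
\begin{enumerate}
\item no edge of $H$ goes from $R$ to a vertex outside $R$, and
\item every vertex of $R$ is reachable from $S$ by a path of at most $h$ edges in $H$.
\end{enumerate}
Its \emph{degree} is the largest in-degree or out-degree in $H$.
\end{definition}

The pair $(\Gamma,S_0)$ is a skeleton of depth $r$, and in a skeleton of depth $0$ we have $S=R$. We represent a skeleton by a procedure $\Look(x)$. It reports whether $x\in S$ and returns the in-neighbors and out-neighbors of $x$ in $H$. The \emph{cost} of the skeleton is the sum, over all $x$, of the running time of $\Look(x)$.

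\begin{observation}\label{obs:prune}
Let $(H,S)$ be a skeleton of depth $h$. Let $H'$ be obtained from $H$ by deleting edges, and let $S\subseteq S'\subseteq R$. If every deleted edge with its tail in $R$ has its head in $S'$, then $(H',S')$ is a skeleton of depth $h$.
\end{observation}

\begin{proof}
A path from $S$ in $H$ stays inside $R$. The part that begins at its last vertex in $S'$ uses no deleted edge.
\end{proof}

\subsection{Low Degrees}

The following lemma halves the depth. The degree that it produces does not depend on the old degree.

\begin{lemma}\label{lem:square}
Let $(H,S)$ be a skeleton of depth $h$, degree at most $D\ge1$ and cost $c$. By storing three more small sets, we obtain a skeleton of depth $\lfloor h/2\rfloor$, degree at most $\tau^2$ and cost at most
\[
c'=(2D)^{O(1)}\bigl(c+\Ot(N)\bigr).
\]
The sets can be computed in time $O(c')$ plus two listings of $R$. The new $\Look$ uses $(2D)^{O(1)}$ words and makes its calls to the old $\Look$ one at a time.
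\end{lemma}

\begin{proof}
Let $H_2$ have an edge $uv$ whenever $H$ has a walk of two edges from $u$ to $v$. Let $S_2$ consist of $S$ and its out-neighbors in $H$. Then $(H_2,S_2)$ is a skeleton of depth $\lfloor h/2\rfloor$: from a path of odd length, drop the first edge. Until the last paragraph, neighbors are taken in $H_2$.

Start with $Z=\emptyset$ and list $R$. Add $u\in R$ to $Z$ if at least $\tau$ out-neighbors of $u$ have no in-neighbor in the current $Z$. Each addition gives at least $\tau$ vertices their first in-neighbor in $Z$, so $Z$ is small. With the final $Z$, define
\begin{align*}
A&=\{v: v\text{ has no in-neighbor in }Z\},\\
B&=\{u: u\text{ has fewer than }\tau\text{ out-neighbors in }A\},\\
X&=\{v\in A: v\text{ has at least }\tau^2\text{ in-neighbors in }B\}.
\end{align*}
Every vertex outside $A$ is in $R$, since $Z\subseteq R$. Moreover, $R\subseteq B$. Indeed, a vertex of $Z$ has no out-neighbor in $A$. A vertex of $R\setminus Z$ had fewer than $\tau$ eligible out-neighbors when it was considered, and $Z$ has only grown since then. Finally, there are fewer than $\tau N$ edges from $B$ to $A$, so $X$ is small. We store $Z$, $X$ and $X\cap R$.

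Let $H'$ consist of the edges of $H_2$ from $B$ to $A\setminus X$, and let
\[
S'=S_2\cup\{v:v\notin A\}\cup(X\cap R).
\]
Then $S'\subseteq R$. If a deleted edge has its tail in $R\subseteq B$, then its head lies in $R$ and outside $A\setminus X$, and hence in $S'$. By Observation~\ref{obs:prune}, $(H',S')$ is a skeleton of depth $\lfloor h/2\rfloor$. Its out-degrees are less than $\tau$ and its in-degrees are less than $\tau^2$.

Consider the greedy test for $x$, the test whether $x\in X$, and the new $\Look(x)$. Each is determined by the stored sets and by the old $\Look(y)$ for the vertices $y$ within six steps of $x$ in $H$, ignoring directions. There are at most $(2D+1)^6$ such vertices. We collect their answers and finish in $\Ot((2D)^{O(1)})$ time. By symmetry, each $y$ is collected for at most $(2D+1)^6$ vertices $x$. This bounds the new cost, and also the time for the two passes that compute first $Z$ and then $X$ and $X\cap R$.
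\end{proof}

\subsection{High Degrees}

We cannot apply Lemma~\ref{lem:square} to $\Gamma$, whose degree may be as large as $n$. We first construct witness sets for which Lemma~\ref{lem:search}(a) applies. The construction is the greedy hitting set algorithm \cite{Lov75}, run on one interval of vertices at a time.

\begin{lemma}\label{lem:hit}
Fix either the in-arrays or the out-arrays of $\Gamma$. Let $U$ be a set of vertices, let $\sigma\ge\tau$ be an integer, and put
\[
t(\sigma)=16\,\tau\sigma\lceil\log N\rceil .
\]
We can compute a packed set $W\subseteq U$ with $|W|\le N/\sigma$ such that, in each of these arrays, every $t(\sigma)$ consecutive $U$-entries include a $W$-entry. This takes one listing of $U$, time $\Ot(t(\sigma)(N+M))$, and $O(N/\tau+\log n)$ further bits.
\end{lemma}

\begin{proof}
Let $\ell=16\sigma\lceil\log N\rceil$. Cut the vertices into $\tau$ intervals of size at most $\lceil N/\tau\rceil$, and treat the intervals in order. For an interval $I$, hold $U_I=U\cap I$ and an initially empty $W_I\subseteq U_I$ as bit vectors. A \emph{window} consists of $\ell$ consecutive $U_I$-entries of an array. It is \emph{open} if it has no $W_I$-entry. There are at most $M\le N^2$ windows, and each contains $\ell$ distinct vertices.

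We perform a round for each $\theta=2^j$, with $j$ decreasing from $2\lceil\log N\rceil$ to $0$. In a round we go through $U_I$ and add to $W_I$ each vertex that currently lies in at least $\theta$ open windows. At the start of the round, every vertex lies in fewer than $2\theta$ open windows. So at most $2\theta|U_I|/\ell$ windows are open, and the round adds at most $2|U_I|/\ell$ vertices. There are at most $3\lceil\log N\rceil$ rounds, so $|W_I|\le|U_I|/\sigma$. After the last round no window is open.

Let $W$ be the union of the sets $W_I$. Among $\tau\ell=t(\sigma)$ consecutive $U$-entries, at least $\ell$ belong to the same interval. They include a window, and hence a $W$-entry.

To count the open windows that contain $v$, follow the cross links to each occurrence of $v$. From there, scan in both directions until $\ell-1$ further $U_I$-entries have been seen or the array ends. In one round, each array position is scanned from at most $2\ell$ occurrences. A round therefore takes $O(\ell(N+M))$ time.
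\end{proof}

\begin{lemma}\label{lem:first}
In cheap time we can compute five small sets that represent a skeleton of depth $r$, degree $(k\log n)^{O(1)}$ and cheap cost. Its $\Look$ procedure uses $(k\log n)^{O(1)}$ bits.
\end{lemma}

\begin{proof}
All neighbors are taken in $\Gamma$. Put $t_1=t(\tau)$, $t_2=t(\tau t_1)$ and $t_3=t(\tau t_2)$. Then $t_1\le t_2\le t_3=O(\tau^6\log^3n)$. We apply Lemma~\ref{lem:hit} three times.
\begin{enumerate}
\item Apply it to the in-arrays with $U=R$ and $\sigma=\tau$, obtaining $W_1$. Let $A$ be the set of vertices with no in-neighbor in $W_1$. Every vertex of $A$ has fewer than $t_1$ in-neighbors in $R$.
\item Apply it to the out-arrays with $U=A$ and $\sigma=\tau t_1$, obtaining $W_2$. Let $B$ be the set of vertices with no out-neighbor in $W_2$. Every vertex of $B$ has fewer than $t_2$ out-neighbors in $A$.
\item Apply it to the in-arrays with $U=B$ and $\sigma=\tau t_2$, obtaining $W_3$. Let $C$ be the set of vertices with no in-neighbor in $W_3$. Every vertex of $C$ has fewer than $t_3$ in-neighbors in $B$.
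\end{enumerate}
The sets $A$, $B$ and $C$ are not stored. Each can be listed in $\Ot(N+M)$ time by scanning the arrays.

Let $Z=R\setminus B$ and $X=A\setminus C$. Every vertex of $Z$ is an in-neighbor, in $R$, of a vertex of $W_2\subseteq A$. Hence $|Z|\le t_1|W_2|\le N/\tau$. Every vertex of $X$ is an out-neighbor, in $A$, of a vertex of $W_3\subseteq B$. Hence $|X|\le t_2|W_3|\le N/\tau$. We store $W_1$, $W_2$, $W_3$, $Z$ and $X\cap R$. Computing them is cheap.

Let $H$ consist of the edges of $\Gamma$ from $B$ to $A\cap C$. Its degree is less than $t_3$. Let
\[
S=S_0\cup\{v:v\text{ has an in-neighbor in }W_1\cup Z\}\cup(X\cap R).
\]
Since $W_1\cup Z\subseteq R$, we have $S\subseteq R$. Let $uv$ be a deleted edge with $u\in R$. If $u\notin B$, then $u\in Z$. If $v\notin A$, then $v$ has an in-neighbor in $W_1$. In the remaining case, $v\in X\cap R$. Thus $v\in S$ in all cases, and Observation~\ref{obs:prune} shows that $(H,S)$ is a skeleton of depth $r$.

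The procedure $\Look(x)$ has three steps. We bound each of them over all $x$.
\begin{enumerate}
\item Scan both arrays of $x$ to decide its membership in $S$, $A$, $B$ and $C$. This takes $\Ot(N+M)$ time in total.
\item If $x\in A\cap C$, do the following for each in-neighbor $u$. Search the out-array of $u$ for a $W_2$-entry, starting at the position of $x$. Report $u$ if none is found. These searches start at distinct $A$-entries. By Lemma~\ref{lem:search}(a), they take $\Ot(t_2M)$ time in total.
\item If $x\in B$, do the following for each out-neighbor $v$. Search the in-array of $v$ for a $W_3$-entry, starting at the position of $x$. These searches start at distinct $B$-entries, so they take $\Ot(t_3M)$ time in total. If none is found, then $v\in C$. In that case scan the in-array of $v$, and report $v$ if $v\in A$. A vertex of $C$ has fewer than $t_3$ in-neighbors in $B$, so these scans also take $\Ot(t_3M)$ time.
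\end{enumerate}
The cost is therefore $\Ot(t_3(N+M))$. The procedure holds only $O(t_3)$ words.
\end{proof}

\section{Build and Query Procedures}\label{sec:build}

To build the oracle for $\Ball(\Lambda,r)$, we construct the skeleton of Lemma~\ref{lem:first}. We then apply Lemma~\ref{lem:square} until the depth is $0$. This takes $\lceil\log(r+1)\rceil=O(\log k)$ applications. To query a vertex $v$, we call the last $\Look$ procedure on $(v,r)$ and return its membership bit.

\begin{lemma}\label{lem:oracle}
The oracle decides membership in $\Ball(\Lambda,r)$. It is built in cheap time, and any sequence of queries about distinct vertices takes cheap time in total.
\end{lemma}

\begin{proof}
The last skeleton has depth $0$, so its set $S$ equals $R$. This proves correctness.

Let $D_j\ge1$ and $c_j$ bound the degree and the cost after $j$ applications of Lemma~\ref{lem:square}. Then $c_0$ is cheap, $D_0=(k\log n)^{O(1)}$, and $D_j=\tau^2$ for $j\ge1$. From $c_{j+1}\le(2D_j)^{O(1)}(c_j+\Ot(N))$ we get, for all $j=O(\log k)$,
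\[
c_j\le(2D_0)^{O(1)}\,(2\tau^2)^{O(\log k)}\,\bigl(c_0+\Ot(N)\bigr).
\]
This is cheap. In particular, powers of $\log n$ enter only through $D_0$, $c_0$ and the additive term, so they do not accumulate from level to level.

Queries do not change the oracle, so the last cost bounds the time for queries about distinct vertices. Building takes the cheap time of Lemma~\ref{lem:first}, plus $O(\sum_jc_j)$, plus $O(\log k)$ listings of $R$.
\end{proof}

\section{Analysis}

\subsection{Correctness}

By Observation~\ref{obs:state} and Lemma~\ref{lem:oracle}, the oracle used in state $d$ recognizes $V_{\le d}$. By Lemma~\ref{lem:phase} and induction on the phases, a run that is not abandoned outputs a correct BFS. The $L$ values of $\rho$ have disjoint kept layers. So for at least one value these layers contain at most $n/L$ vertices, and that run is not abandoned.

\subsection{Space}

At any moment the working memory holds the following.
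\begin{enumerate}
\item \emph{Landmarks.} There are $O(1)$ packed subsets of $V$, each of size at most $n/L$. They take $O((n/k^2)\log k+\log n)$ bits.
\item \emph{The current phase.} The sets $T$ and $\Done$ and the table of Lemma~\ref{lem:layer} take $O(b\log n)$ bits.
\item \emph{The oracle.} There are $O(\log k)$ small sets. Since $N/\tau\le3n/k^3$, they take $O((n/k^3)\log^2k+\log k\log n)$ bits.
\item \emph{Listings and bit vectors.} There are $O(1)$ active listings from Lemma~\ref{lem:ball} and $O(1)$ bit vectors from Lemma~\ref{lem:hit}. Each takes $O(n/k)$ bits.
\item \emph{The recursion of $\Look$.} It has $O(\log k)$ levels, each of $(k\log n)^{O(1)}$ bits.
\end{enumerate}
The total is $O(n/k)$ bits.

\subsection{Running Time}

A phase takes cheap time, by Lemmas~\ref{lem:phase} and~\ref{lem:oracle}. Consider a phase that does not end its run. The layers it outputs, together with the following layer, contain more than $b$ vertices. The following layer is output by the next phase. So this phase and the next together output more than $b$ vertices, and a run has $O(n/b)=O(k\log n)$ phases. There are at most $L+1$ runs. The total time is therefore cheap, which proves Theorem~\ref{thm:main}.

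\subsection{Input without Cross Links}\label{sec:nolinks}

Cross links are used only to find the starting position of $\Search$ and in Lemma~\ref{lem:hit}. Without them, two changes give a Las Vegas algorithm with the same space bound and cheap expected time.

First, let $\Search$ alternate between inspecting a random entry and taking one step of a left-to-right scan. Its answer is always correct. On an array with $d$ entries, of which $w$ are in $W$, it makes $O(d/(1+w))$ inspections in expectation. In Lemma~\ref{lem:search}(a), an array with $z$ entries from $U$ has $w\ge\lfloor z/t\rfloor$. In Lemma~\ref{lem:search}(b), the $j$-th search has $w\ge j-1$. Both bounds therefore hold in expectation. These random choices affect no answer, so the cost bounds carry over by linearity of expectation.

Second, in Lemma~\ref{lem:hit}, put each vertex of $U_I$ into $W_I$ independently with probability $1/(4\sigma)$. Check in one pass that $|W_I|\le|U_I|/\sigma$ and that no window is open, and repeat if the check fails. By Markov's inequality and a union bound, it fails with probability at most $1/4+N^2e^{-\ell/(4\sigma)}<1/2$.

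\section{Strongly Connected Components}

We now prove Theorem~\ref{thm:scc}. Random pivots have been used to reduce this problem to reachability in parallel algorithms \cite{FHP00,Sch08}. Those reductions are recursive, whereas we can afford to nest searches only to constant depth. We therefore work with a single sample.

Let $\Fwd(Y)$ be the set of vertices reachable from $Y$, and let $\Bwd(Y)$ be the set of vertices that reach $Y$. The component of $x$ is $\Comp(x)=\Fwd(x)\cap\Bwd(x)$. A set is \emph{closed} if no edge leaves it. We build a chain of closed sets from $\emptyset$ to $V$ in which each difference is either a single component or fits in memory.

Cut $V$ into $q=\lceil n/b\rceil$ intervals of at most $b$ vertices. Call a set \emph{accessible} if its intersection with any given interval can be computed in cheap time using $O(n/k)$ bits. An accessible set can be listed and counted in cheap time. Boolean combinations of $O(1)$ accessible sets are accessible.

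If $Y$ is accessible, then so is $\Fwd(Y)$. For each interval $I$, run the algorithm of Section~\ref{sec:algo} from $F=Y\cap I$, and mark the output vertices that lie in the requested interval. The same holds for $\Bwd(Y)$, using the reversed graph. Below, these operations are nested only a constant number of times.

\paragraph{The pivots.}
Draw $\lceil4q\ln n\rceil$ vertices independently and uniformly, and retain one from each component that is hit. Call the retained vertices \emph{pivots}. Consider the at most $2n^2$ sets
\[
\Fwd(v)\qquad\text{and}\qquad\bigl(\Fwd(v)\cap\Bwd(x)\bigr)\setminus\Comp(x),\qquad v,x\in V.
\]
Each is a union of components. If one has more than $b$ vertices, the sample misses it with probability at most $n^{-4}$. So with probability at least $1/2$, each of these sets that has more than $b$ vertices contains a pivot. In that case we call the sample \emph{good}.

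Sort the pivots as $p_1,\dots,p_g$ by nondecreasing $|\Fwd(p_i)|$. If $p_i$ reaches $p_j$ and $i\ne j$, then $i>j$. Define
\[
U_j=V\setminus\Bwd(\{p_j,\dots,p_g\})\quad(1\le j\le g+1),\qquad
U'_0=\emptyset,\qquad U'_j=U_j\cup\Comp(p_j)\quad(1\le j\le g).
\]
Each $U_j$ is closed, and $U_{g+1}=V$. A vertex reachable from $p_j$ reaches no later pivot, so it lies in $U_j$ or in $\Comp(p_j)$. Hence each $U'_j$ is closed as well, and
\[
\emptyset=U'_0\subseteq U_1\subseteq U'_1\subseteq U_2\subseteq\dots\subseteq U'_g\subseteq U_{g+1}=V .
\]
The difference $U'_j\setminus U_j$ is the single component $\Comp(p_j)$. It remains to refine the steps from $U'_j$ to $U_{j+1}$.

\begin{lemma}\label{lem:pivot}
If the sample is good, $0\le j\le g$ and $v\in U_{j+1}$, then $|\Fwd(v)\setminus U'_j|\le b$.
\end{lemma}

\begin{proof}
If $j=0$, then $\Fwd(v)$ contains no pivot, and the claim follows. Let $j\ge1$. Every vertex of $\Fwd(v)\setminus U'_j$ lies in $U_{j+1}\setminus U_j$, so it reaches $p_j$. It therefore belongs to $(\Fwd(v)\cap\Bwd(p_j))\setminus\Comp(p_j)$. A pivot $p_i$ in this set would reach $p_j$ with $i\ne j$, so $i>j$. It would also be reachable from $v$, which contradicts $v\in U_{j+1}$. The set thus contains no pivot and has at most $b$ vertices.
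\end{proof}

\paragraph{The chain.}
For fixed $j$ and $0\le z\le n$, let
\[
Y_z=U'_j\cup\Fwd(U_{j+1}\cap\{1,\dots,z\}).
\]
These sets are closed and accessible, and they grow from $Y_0=U'_j$ to $Y_n=U_{j+1}$. Start with $z=0$. By binary search, find the largest $z'\le n$ with $|Y_{z'}\setminus Y_z|\le2b$. Call $Y_{z'}\setminus Y_z$ a \emph{piece}, and continue from $z'$ until $z'=n$. If $z'<n$ and the piece has at most $b$ vertices, reject the sample.

By Lemma~\ref{lem:pivot}, for a good sample each increment of $z$ adds at most $b$ vertices. So a good sample is never rejected. Any sample that is not rejected yields at most $q+g+1=(k\log n)^{O(1)}$ pieces over all $j$. We test samples without producing output until one is not rejected. This takes at most two trials in expectation, and each trial is cheap.

\paragraph{The output.}
We now go through the chain in increasing order. Each component $\Comp(p_j)$ is listed directly. Each piece is loaded into a table of $O(b\log n)=O(n/k)$ bits. We run Tarjan's algorithm \cite{Tar72} on the subgraph that the piece induces, reading the edges from the input. This takes $\Ot(n+m)$ time and $O(b\log n)$ bits, and it outputs the components of that subgraph in reverse topological order.

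A path between two vertices of a difference of nested closed sets stays inside the difference, and the difference is a union of components. So the components found are components of $G$. Since all sets in the chain are closed, every component is output after all other components that it reaches. Applying the procedure to the reversed graph gives topological order. This proves Theorem~\ref{thm:scc}.

\end{document}
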